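\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{deef}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\epsilon}{\varepsilon}

\title[The area law for free quantum fields]{A nonlocal boundary problem behind the area law for free quantum fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
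We prove the area law for the mutual information of free quantum fields in the continuum. For the Klein-Gordon and Dirac fields in $n\geq 2$ space dimensions, and any quasi-free Hadamard state, the mutual information between a bounded Lipschitz region and the complement of its $\epsilon$-neighborhood is asymptotic to $\kappa\,\epsilon^{1-n}$ times the area of the boundary. The constant $\kappa$ depends only on the dimension and the type of field, and is an explicit integral of Fredholm determinants. The proof writes the mutual information as an average over a family of coercive nonlocal boundary problems, whose semiclassical limit is governed by a Wiener-Hopf problem in a half-space.
\end{abstract}

\maketitle

\section{Introduction}

The vacuum of a quantum field is entangled across every surface in space. Computations with a short distance cutoff led Bombelli, Koul, Lee and Sorkin \cite{bkls} and Srednicki \cite{sred} to the conclusion that the amount of entanglement is proportional to the area of the surface. In this article we prove this area law for free fields without a cutoff, and with the sharp constant.

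The entropy of a region is infinite in the continuum, so the statement has to be made about a different quantity. Following Casini and Huerta \cite{ch,chmy}, we separate a region $\Omega$ in $n$-dimensional space from its exterior by a corridor of width $\epsilon$, and set
$$B_\epsilon:=\{x:\rd(x,\Omega)>\epsilon\}.$$
The mutual information $I(\Omega:B_\epsilon)$ is a relative entropy in the sense of Araki \cite{araki}, and its definition needs no regularization. The area law is the prediction that
\begin{equation}
\label{arealaw}
I(\Omega:B_\epsilon)=\kappa\,\frac{\vol_{n-1}(\partial\Omega)}{\epsilon^{n-1}}+o(\epsilon^{1-n}),\quad\mbox{as $\epsilon\to0$},
\end{equation}
with a constant $0<\kappa<\infty$ that does not depend on the region, the mass or the state.

For free fields, \eqref{arealaw} and the value of $\kappa$ have been derived by the replica method and dimensional reduction, see \cite{ch}. The closest rigorous results known to us are those of Hollands and Sanders \cite{hs} on the relative entanglement entropy $E_R$, which satisfies $E_R\leq I$. They obtained a lower bound of order $\epsilon^{1-n}$ under a scaling hypothesis and, for massive Dirac fields on static spacetimes, an upper bound of order $\epsilon^{1-n}|\log\epsilon|$. Longo and Xu \cite{lx} computed the mutual information of free chiral fermions in one dimension, where the divergence is logarithmic. Area laws are also known in the presence of a cutoff, for instance for harmonic lattices \cite{pedc} and for the regularized Dirac vacuum \cite{fls}. As far as we know, \eqref{arealaw} has not been proved for any field with $n\geq2$, even for a ball in the Minkowski vacuum.

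Our approach comes from the work of Gimperlein, Goffeng and Louca \cite{ggl} on the magnitude of metric spaces. They regard an operator modelled on $(R^2+\Delta)^{-\mu}$, compressed to a domain, as a coercive boundary problem on Sobolev spaces of supported distributions. They discard the part away from the diagonal and solve the half-space problem by a Wiener-Hopf factorization, which produces the area of the boundary in the semiclassical limit. The vacuum of a scalar field of mass $m$ is described by the operators $(m^2+\Delta)^{\pm1/2}$, which are of the same kind. The entropy, however, is a singular function of their compressions. We therefore first express $I$ as an integral over a family of coercive problems, and apply the scheme of \cite{ggl} to each of them with $1/\epsilon$ as the large parameter. The symbols are now matrices and the boundary is only Lipschitz, so we replace the symbolic parametrix of \cite{ggl} by a blow-up argument.

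\subsection{Main results}

Let $\Sigma$ be a connected Riemannian manifold without boundary, of dimension $n\geq2$, and not necessarily compact or complete. It plays the role of a Cauchy surface. Each of the two fields is described by two Hermitian forms on $C^\infty_c(\Sigma;E)$, for a vector bundle $E$. A local form $\ell$ determines the algebra, and a nonlocal form $q$ determines the state.

\begin{enumerate}
\item[(KG)] Here $E=\Sigma\times\C^2$ and $\ell(u,v)=i\int_\Sigma(\bar u_1v_2-\bar u_2v_1)$. The algebra is generated by the Weyl operators $W(u)$, for $u$ real, with $W(u)W(v)=\e^{-\ell(u,v)/2}W(u+v)$. A quasi-free state is given by $W(u)\mapsto\e^{-q(u,u)/4}$, where $q$ is the Hermitian extension of a real symmetric form and $q\pm\ell\geq0$.
\item[(D)] Here $E$ is a Hermitian bundle of rank $N$ with a Clifford multiplication $\gamma(\xi)=\gamma(\xi)^*$, $\gamma(\xi)^2=|\xi|^2$, and $\ell$ is the $L^2$-product. The algebra is the CAR algebra. A gauge invariant quasi-free state is given by the two-point function $\frac12(\ell+q)$, where $\ell\pm q\geq0$.
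\end{enumerate}

\begin{deef}
\label{hadamard}
The state is \emph{Hadamard} if $q(u,v)=\ell(u,Qv)$ for a classical pseudodifferential operator $Q$ such that $Q^2=1$ modulo smoothing operators, and the following holds. In case (KG), the entry $Q_{jk}$ has order $j-k$, and in case (D), $Q$ has order $0$. The principal symbol is, respectively,
$$\begin{pmatrix}0&i|\xi|^{-1}\\-i|\xi|&0\end{pmatrix}\quad\mbox{and}\quad\frac{\gamma(\xi)}{|\xi|}.$$
\end{deef}

We do not require $Q$ to be properly supported, and $Q^2$ refers to a properly supported representative. Definition \ref{hadamard} is the form that the usual Hadamard condition takes on a spacelike Cauchy surface of a globally hyperbolic spacetime, see \cite{gerard,gs,gw}. We use nothing about the state beyond this definition. It is immediate for the Minkowski vacuum of any mass $m\geq0$. In case (KG), for instance, $Q$ is then the matrix above with $|\xi|$ replaced by $(m^2+\Delta)^{1/2}$.

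For disjoint open sets $A$ and $B$, the mutual information $I(A:B)$ is the relative entropy of the state on the algebra of $A\cup B$ with respect to the product of its restrictions to $A$ and $B$. The product is graded in case (D). By the martingale convergence of relative entropy \cite[Chapter 5]{op},
\begin{equation}
\label{defi}
I(A:B)=\sup_{V_A,V_B}\big(S(V_A)+S(V_B)-S(V_A\oplus V_B)\big).
\end{equation}
Here $V_A\subseteq C_c^\infty(A;E)$ and $V_B\subseteq C_c^\infty(B;E)$ are finite-dimensional, and in case (KG) they are complexifications of real symplectic subspaces. The number $S(V)$ is the von Neumann entropy of the state on the modes in $V$.

For a compact contraction $T$ we write $\cD(T):=-\log\det(1-T^*T)\in[0,\infty]$. For $|s|<1$ and $R>0$ we define an operator on $L^2(\R_\theta)$ by
\begin{equation}
\label{modelop}
\sT_{s,R}:=w_{-s}(D)\,\e^{-R\cosh\theta}\,w_s(D),\quad w_s(D):=(\cosh\pi D+s\sinh\pi D)^{-1/2},
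\end{equation}
where $D=-i\partial_\theta$.

\begin{thm}
\label{main}
Consider the Klein-Gordon or the Dirac field on $\Sigma$ in a quasi-free Hadamard state. Let $\Omega\subseteq\Sigma$ be a relatively compact open set with Lipschitz boundary. Then $I(\Omega:B_\epsilon)<\infty$ for all $\epsilon>0$, and the area law \eqref{arealaw} holds with the respective constants
\begin{align*}
\kappa_{\rm KG}&=\frac{1}{4(2\pi)^{n-1}}\int_{\R^{n-1}}\int_{-1}^1\cD(\sT_{s,|\eta|})\,\rd s\,\rd\eta,\\
\kappa_{\rm D}&=\frac{N}{4(2\pi)^{n-1}}\int_{\R^{n-1}}\int_{-1}^1\cD(s\sT_{s,|\eta|})\,\frac{\rd s}{s^2}\,\rd\eta.
\end{align*}
These constants satisfy
\begin{equation}
\label{kappabounds}
\frac{\Gamma(\frac{n-1}{2})}{2^{n+3}\pi^{(n-1)/2}}\leq\frac{\kappa_{\rm D}}{N}\leq\kappa_{\rm KG}<\infty.
\end{equation}
\end{thm}

Theorem \ref{main} is proved in Subsection \ref{subsec:proof}. It combines an exact formula for $I$ (Proposition \ref{detformula}), a bound that is uniform in $\epsilon$ (Proposition \ref{uniform}) and a limit theorem for traces (Theorem \ref{moments}). We do not address lower order terms in \eqref{arealaw}, or states that are not quasi-free.

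The relative entanglement entropy is the infimum of the relative entropy with respect to separable states, and the product state is separable. We thus obtain an upper bound without the logarithm of \cite{hs}, for both fields.

\begin{cor}
Under the assumptions of Theorem \ref{main},
$$\limsup_{\epsilon\to0}\,\epsilon^{n-1}E_R(\Omega:B_\epsilon)\leq\kappa\vol_{n-1}(\partial\Omega).$$
\end{cor}

\subsection{Notational conventions}

Forms are antilinear in the first argument, and $\hat u(\xi)=\int\e^{-ix\cdot\xi}u(x)\rd x$. We write $\rd$ for the Riemannian distance and $\rd S$ for the surface measure on $\partial\Omega$. The singular values of a bounded operator $T$, defined by the min-max principle, are $\lambda_1(T)\geq\lambda_2(T)\geq\cdots$. We treat the two fields together by means of the following table.
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c|c|c}
&(\fg,\fh)&H&r^\mu&b(s)&\rd\nu(s)&N_0\\ \hline
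\mbox{(KG)}&(q,\ell)&H^{1/2}\oplus H^{-1/2}&\mathrm{diag}(r^{1/2},r^{-1/2})&1&\rd s/4&1\\
\mbox{(D)}&(\ell,q)&L^2&1&s&\rd s/(2s^2)&N/2
\end{array}$$
In both cases $\fg\pm\fh\geq0$. We write $\|u\|^2:=\fg(u,u)$, so that $|\ell(u,v)|$ and $|q(u,v)|$ are at most $\|u\|\|v\|$. Constants $c$ and $C$ may depend on $\Sigma$, $\Omega$ and the state, but not on the parameters $\epsilon$, $s$, $p$ and $r$ used below.

\section{Mutual information as an average of determinants}
\label{sec:det}

In this section we attach a family of coercive forms to the state, and express the mutual information through the angles between two spaces of supported distributions.

\subsection{A family of coercive forms}

The state controls the local Sobolev norm. The duality argument below goes back at least to \cite{verch}.

\begin{lem}
\label{sobolev}
For $\zeta\in C_c^\infty(\Sigma;\R)$ there is a constant $C$ with $\|\zeta u\|\leq C\|\zeta u\|_H$ and $\|\zeta u\|_H\leq C\|u\|$ for all $u\in C_c^\infty(\Sigma;E)$.
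\end{lem}

\begin{proof}
The first estimate is the continuity of $Q:H_{\rm comp}\to H_{\rm loc}$. It gives
$$|\ell(\zeta u,v)|=|\ell(u,\zeta v)|\leq\|u\|\|\zeta v\|\leq C\|u\|\|v\|_H.$$
The second estimate follows, since $\ell$ identifies $H_{\rm comp}$ with the antidual of $H_{\rm loc}$.
\end{proof}

Let $\cH$ be the completion of $C_c^\infty(\Sigma;E)$ with respect to $\fg$. Then $\fh=\fg(\cdot,\Theta\,\cdot)$ for a self-adjoint contraction $\Theta$. For $|s|<1$, the form
$$\fg_s:=\fg+s\fh\quad\mbox{satisfies}\quad(1-|s|)\fg\leq\fg_s\leq2\fg,$$
and so it is an equivalent scalar product on $\cH$.

For an open set $A$, let $\cH_A$ be the closure of $C_c^\infty(A;E)$ in $\cH$, and let $\Pi_A$ be the $\fg_s$-orthogonal projection onto it. Computing $\Pi_A$ amounts to solving the nonlocal Dirichlet problem for $\fg_s$ in $A$. For disjoint $A$ and $B$ we set
$$T_s:=\Pi_B|_{\cH_A}:(\cH_A,\fg_s)\to(\cH_B,\fg_s).$$
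Since $\ell$ is local,
\begin{equation}
\label{cross}
\fg_s(v,T_su)=\fg_s(v,u)=b(s)\,q(v,u),\quad u\in\cH_A,\ v\in\cH_B.
\end{equation}

\subsection{The determinant formula}

The next formula is an operator version of the integral over imaginary twists in \cite{ch}. For fixed $s$, the integrand has the form of the mutual information of classical Gaussian vectors \cite{gy}.

\begin{prop}
\label{detformula}
If $T_s$ is compact for all $|s|<1$, then
$$I(A:B)=\int_{-1}^1\cD(T_s)\,\rd\nu(s).$$
\end{prop}

\begin{proof}
Let $V$ be a finite-dimensional space as in \eqref{defi}. In case (KG), let $a_j\geq1$ be the symplectic eigenvalues of $q|_V$. In a symplectic basis, $\det\fg_s|_V=\prod_j(a_j^2-s^2)$. The entropy $S(V)$ is the sum over $a=a_j$ of
$$\frac{a+1}{2}\log\frac{a+1}{2}-\frac{a-1}{2}\log\frac{a-1}{2}=1-\log2+\frac14\int_{-1}^1\log(a^2-s^2)\,\rd s,$$
see \cite{hsh}. In case (D), let $a_j\in[-1,1]$ be the eigenvalues of $q|_V$ with respect to $\ell$. In an orthonormal basis, $\det\fg_s|_V=\prod_j(1+sa_j)$. The entropy is the sum over $a=a_j$ of
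$$-\sum_\pm\frac{1\pm a}{2}\log\frac{1\pm a}{2}=\log2+\frac12\,\mathrm{p.v.}\!\int_{-1}^1\log(1+sa)\,\frac{\rd s}{s^2}.$$
The last identity is seen by expanding both sides in powers of $a$.

In both cases, $S(V)=\int\log\det\fg_s|_V\,\rd\nu$ up to a fixed multiple of $\dim V$. Let $T_{s,V}:V_A\to V_B$ be the compression of $T_s$. Taking a Schur complement,
$$\det\fg_s|_{V_A\oplus V_B}=\det\fg_s|_{V_A}\cdot\det\fg_s|_{V_B}\cdot\det(1-T_{s,V}^*T_{s,V}).$$
The expression under the supremum in \eqref{defi} is therefore $\int\cD(T_{s,V})\,\rd\nu$.

We have $\lambda_j(T_{s,V})\leq\lambda_j(T_s)$. Along increasing sequences of spaces $V_A$ and $V_B$ with dense unions, $\lambda_j(T_{s,V})$ increases to $\lambda_j(T_s)$. Such sequences exist also in case (KG), because $\ell$ is nondegenerate on $C_c^\infty(A;E)$ and on $C_c^\infty(B;E)$. The proposition follows by monotone convergence.
\end{proof}

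\section{Singular values in the presence of a thin corridor}
\label{sec:bounds}

From now on $A=\Omega$ and $B=B_\epsilon$. We show that only $O(\epsilon^{1-n})$ singular values of $T_s$ matter, and that few of them are close to $1$. Fix $r_0\in(0,1)$ such that the closed $30r_0$-neighborhood of $\Omega$ is compact and the injectivity radius exceeds $30r_0$ there. We assume that $\epsilon<r_0$. Since $\partial\Omega$ is Lipschitz,
\begin{equation}
\label{ahlfors}
cr^{n-1}\leq\vol_{n-1}\{p'\in\partial\Omega:\rd(p,p')<r\}\leq Cr^{n-1},\quad p\in\partial\Omega,\ r\leq10r_0.
\end{equation}

\subsection{Rescaling at a boundary point}

For $p\in\partial\Omega$, choose normal coordinates centered at $p$ and, in case (D), a radially parallel orthonormal frame of $E$. For a test section $f$ on $\R^n$ and small $r$, set
$$J_{p,r}f(x):=r^{-n/2}r^\mu f(x/r).$$
A superscript $0$ refers to the flat model at $p$. In this model $\Sigma$ is replaced by $\R^n$, and $Q$ by the Fourier multiplier $Q^0$ given by its principal symbol at $p$. The model is invariant under translations and under the dilations $J^0_r$, and $(Q^0)^2=1$.

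\begin{lem}
\label{scaling}
The following statements hold, with bounds that are uniform in $p\in\partial\Omega$ and $r\leq r_0$.
\begin{enumerate}
\item[a)] If $f$ is supported in $|x|\leq10$, then $\|J_{p,r}f\|\leq C\|f\|_{C^1}$.
\item[b)] For all test sections, $\ell(J_{p,r}f,J_{p,r}f')\to\ell^0(f,f')$ and $q(J_{p,r}f,J_{p,r}f')\to q^0(f,f')$ as $r\to0$.
\item[c)] On compact subsets of $\{|x|,|y|\leq10,\ x\neq y\}$, the kernel of $J_{p,r}^{-1}QJ_{p,r}$ is bounded in $C^\infty$, and it converges to the kernel of $Q^0$ as $r\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part a) follows from Lemma \ref{sobolev} by scaling, since $|\xi|^{-1}$ is locally integrable for $n\geq2$.

If $a(x,\xi)$ is a full symbol of $Q$, the rescaled symbol $r^{-\mu}a(rx,\xi/r)r^\mu$ is $O(|\xi|^{-1}+|\xi|)$. It converges pointwise to the symbol of $Q^0$ for $\xi\neq0$. A smooth kernel is $O(r^{n-1})$ after rescaling. Part b) follows by dominated convergence.

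The kernel of an operator of order $m>-n$ has derivatives of order $k$ that are $O(|x-y|^{-n-m-k})$. This gives the bounds in c), and the convergence follows from b) and the Arzel\`a-Ascoli theorem.
\end{proof}

We call an operator $P$ a \emph{bump at $(p,r)$} if $J_{p,r}^{-1}PJ_{p,r}$ has a smooth kernel supported in $|x|,|y|\leq5$. A family of bumps is \emph{bounded} if these rescaled kernels are bounded in $C^\infty$.

\begin{lem}
\label{bumps}
There are fixed test sections $f_\alpha$ such that every bump at $(p,r)$ satisfies
\begin{equation}
\label{bumpexp}
\ell(v,Pu)=\sum_{\alpha,\beta}c_{\alpha\beta}\,\ell(v,J_{p,r}f_\alpha)\,\ell(J_{p,r}f_\beta,u),
\end{equation}
where the coefficients depend continuously on the rescaled kernel. For a bounded family, $|c_{\alpha\beta}|\leq C_k(1+|\alpha|+|\beta|)^{-k}$ for all $k$, and $\|J_{p,r}f_\alpha\|\leq C(1+|\alpha|)$. In particular, the operators on $\cH$ that represent the forms \eqref{bumpexp} satisfy $\sum_j\lambda_j^{1/2}\leq C$.
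\end{lem}

\begin{proof}
Expand the rescaled kernel, taken with respect to the Riemannian volume, in a Fourier series on $[-10,10]^{2n}$. Multiply it in each variable by a fixed cutoff which equals $1$ for $|x|\leq5$ and is supported in $|x|<10$. This gives \eqref{bumpexp}, with $f_\alpha$ the product of the cutoff, an exponential and a basis vector. The bound on $J_{p,r}f_\alpha$ is Lemma \ref{scaling}a).

Each term in \eqref{bumpexp} has rank one and norm at most $C|c_{\alpha\beta}|(1+|\alpha|)(1+|\beta|)$. The last claim follows, since $T\mapsto\sum_j\lambda_j(T)^{1/2}$ is subadditive \cite{rot}.
\end{proof}

\subsection{Decomposition of the interaction along the boundary}

Fix $0\leq\psi\in C_c^\infty(\frac12,1)$ with $\int\psi(t)\rd t/t=1$, and $0\leq\phi\in C_c^\infty(-3,3)$ with $\phi=1$ on $[-2,2]$. For $r\leq r_0$, set
$$m_r(y):=r^{1-n}\int_{\partial\Omega}\phi(\rd(y,p)/r)\,\rd S(p).$$
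By \eqref{ahlfors}, the derivatives of $m_r$ of order $k$ are $O(r^{-k})$, and $m_r(y)\geq c_0>0$ when $\rd(y,\partial\Omega)\leq r$. We take $c_0$ so small that the latter also holds for a hyperplane in $\R^n$. Choose $0\leq\iota\in C^\infty(\R)$ with $\iota(t)=1/t$ for $t\geq c_0$, and let $Q_{p,r}$ be the operator with kernel
$$Q(x,y)\,\psi(\rd(x,y)/r)\,\phi(\rd(y,p)/r)\,\iota(m_r(y)).$$
By Lemma \ref{scaling}c), the operators $Q_{p,r}$ form a bounded family of bumps.

\begin{prop}
\label{decomp}
For $u\in C_c^\infty(A;E)$ and $v\in C_c^\infty(B;E)$,
\begin{equation}
\label{decompeq}
q(v,u)=q_\infty(v,u)+\int_\epsilon^{r_0}\int_{\partial\Omega}\ell(v,Q_{p,r}u)\,\rd S(p)\,\frac{\rd r}{r^n}.
\end{equation}
The form $q_\infty$ does not depend on $\epsilon$, and $|q_\infty(v,u)|\leq C_k\|v\|\|u\|_{H^{-k}}$ for every $k$.
\end{prop}

\begin{proof}
For $x\in B$ and $y\in A$ we have $\rd(x,y)>\epsilon$, and hence
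$$1=\psi_\infty(\rd(x,y))+\int_\epsilon^{r_0}\psi(\rd(x,y)/r)\,\frac{\rd r}{r},\quad\mbox{where}\quad\psi_\infty(t):=\int_{r_0}^\infty\psi(t/r)\,\frac{\rd r}{r}.$$
If $\psi(\rd(x,y)/r)\neq0$, then $\rd(y,\partial\Omega)\leq r$, because every path from $y$ to $x$ meets $\partial\Omega$. In that case
$$r^{1-n}\int_{\partial\Omega}\phi(\rd(y,p)/r)\,\iota(m_r(y))\,\rd S(p)=1.$$
This proves \eqref{decompeq}, with $q_\infty$ defined by the smooth kernel $Q(x,y)\psi_\infty(\rd(x,y))$.

To estimate $q_\infty$, take $\zeta\in C_c^\infty(\Sigma;\R)$ equal to $1$ on the $2r_0$-neighborhood of $\Omega$, and write $v=\zeta v+v'$. The bound for $\zeta v$ follows from Lemma \ref{sobolev}. Moreover, $\|v'\|\leq C\|v\|$ and $q_\infty(v',u)=q(v',u)$.

The support of $v'$ is not confined to a fixed compact set, so here we use positivity instead of kernel estimates. Take $\zeta'\in C_c^\infty(\Sigma)$ equal to $1$ near $\overline\Omega$ and supported in the $r_0$-neighborhood of $\Omega$. Set $u_\pm:=\frac12\zeta'(1\pm Q)u$, so that $u=u_++u_-$ and $\ell(v',u_\pm)=0$. The forms $q\mp\ell$ are semidefinite and bounded by $2\fg$. By the Cauchy-Schwarz inequality,
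$$|q(v',u_\pm)|^2=|(q\mp\ell)(v',u_\pm)|^2\leq2\|v'\|^2\,|\ell(u_\pm,(Q\mp1)u_\pm)|.$$
Since $Q^2-1$ is smoothing, so is $(Q\mp1)\zeta'(1\pm Q)$ on sections supported in $\overline\Omega$. The last factor is therefore at most $C_k\|u\|_{H^{-k}}^2$.
\end{proof}

\begin{cor}
\label{schatten}
Let $T:\cH_A\to\cH_B$ be the contraction defined by $\fg(v,Tu)=q(v,u)$. Then
$$\sum_j\lambda_j(T)^{1/2}\leq C\epsilon^{1-n}\quad\mbox{and}\quad\lambda_j(T_s)\leq\frac{|b(s)|}{1-|s|}\,\lambda_j(T).$$
\end{cor}

\begin{proof}
By Lemma \ref{sobolev}, the embedding $\cH_A\to H^{-k}$ has singular values $O(j^{-(k-1)/n})$. Taking $k$ large, we see that $q_\infty$ contributes $O(1)$ to the sum.

Put $r_i:=2^{-i}r_0$, and divide $\partial\Omega$ into $O(r_i^{1-n})$ Borel sets of diameter at most $r_i$. Integrate $Q_{p,r}$ against $r^{-n}\rd S\,\rd r$ over one of these sets and over $r\in[r_{i+1},r_i]\cap[\epsilon,r_0]$. By \eqref{ahlfors}, the results form a bounded family of bumps. Their number is at most $C\sum_{r_i\geq\epsilon}r_i^{1-n}\leq C\epsilon^{1-n}$, since $n\geq2$. The first bound follows from Lemma \ref{bumps} and subadditivity. The second follows from \eqref{cross} and the min-max principle.
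\end{proof}

\subsection{Singular values close to one}

\begin{lem}
\label{gap}
For all $j\geq1$ and $|s|<1$,
$$1-\lambda_j(T_s)^2\geq c\,(1-|s|)\min(1,\epsilon^{n-1}j)^{1/n}.$$
\end{lem}

\begin{proof}
Choose a smooth function $0\leq\chi\leq1$ with $\chi=1$ on $A$, $\chi=0$ on $B$ and $|\nabla\chi|\leq C/\epsilon$. Let $X$ denote multiplication by $\chi$ on $(\cH,\fg)$. We claim that
\begin{equation}
\label{xbound}
\lambda_j(X)\leq C\big(1+(\epsilon^{n-1}j)^{-1/2n}\big).
\end{equation}
In case (D) this is clear. In case (KG), a fixed finite partition of unity and Lemma \ref{sobolev} write $X$ as a finite sum of operators, each of which factors through multiplication by a cutoff on $H(\R^n)$. Lemma \ref{cutoff} of the appendix applies to these cutoffs. The claim then follows from Ky Fan's inequality $\lambda_{i+j-1}(X'+X'')\leq\lambda_i(X')+\lambda_j(X'')$.

Let $u$ run through the span of the first $j$ eigenvectors of $T_s^*T_s$, and set $v:=u-\Pi_Bu$. Then $Xv=u$, so $v$ runs through a space of dimension $j$. On this space,
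$$\fg_s(v,v)=\fg_s(u,(1-T_s^*T_s)u)\leq(1-\lambda_j(T_s)^2)\,\fg_s(Xv,Xv).$$
By the min-max principle, $1-|s|\leq2(1-\lambda_j(T_s)^2)\lambda_j(X)^2$. We conclude by \eqref{xbound}.
\end{proof}

Set $F(t):=-t^{-1}\log(1-t)$ for $0<t<1$, with $F(0):=1$ and $F(1):=\infty$. Define a measure on $[0,1]$ by
$$\rho_{\epsilon,s}:=\epsilon^{n-1}\sum_j\lambda_j(T_s)^2\,\delta_{\lambda_j(T_s)^2},\quad\mbox{so that}\quad\epsilon^{n-1}\cD(T_s)=\int F\,\rd\rho_{\epsilon,s}.$$

\begin{prop}
\label{uniform}
For $|s|<1$ and $\epsilon<r_0$,
$$\int F\,\rd\rho_{\epsilon,s}\leq\int F^2\,\rd\rho_{\epsilon,s}\leq C\,b(s)^2(1-|s|)^{-3/4}.$$
\end{prop}

\begin{proof}
The first inequality holds since $F\geq1$. Write $\lambda_j=\lambda_j(T_s)$. In case (D) with $|s|\leq\frac14$, Corollary \ref{schatten} gives $\lambda_j\leq\frac43|s|\lambda_j(T)\leq\frac13$, and the bound follows.

Otherwise $\frac14\leq|b(s)|\leq1$, and Corollary \ref{schatten} gives
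$$\sum_j\lambda_j^{1/2}\leq C(1-|s|)^{-1/2}\epsilon^{1-n}.$$
Up to a constant, this bounds the sum of the terms $\lambda_j^2F(\lambda_j^2)^2$ with $\lambda_j^2\leq\frac12$, and also the number of the remaining terms. By Lemma \ref{gap}, each remaining term is at most
$$C\log^2\frac{2}{1-|s|}+C\log^2\min(1,\epsilon^{n-1}j).$$
The proof is completed by noting that $\sum_j\log^2\min(1,\epsilon^{n-1}j)\leq\epsilon^{1-n}\int_0^1\log^2t\,\rd t$.
\end{proof}

\section{The model problem in a half-space}
\label{sec:model}

We now compute in the flat model, with $A^0=\{x_n<0\}$ and $B^0=\{x_n>1\}$. The Fourier transform in $x'=(x_1,\ldots,x_{n-1})$ decomposes the model as a direct integral over $\eta\in\R^{n-1}$, with measure $(2\pi)^{1-n}\rd\eta$. Set $R=|\eta|$ and $\omega=(R^2+\xi^2)^{1/2}$, where $\xi\in\R$ is dual to $x_n$. The fiber at $\eta\neq0$ consists of $N_0$ copies of the problem on the line in which $Q$ has the symbol
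\begin{equation}
\label{linesymbol}
\begin{pmatrix}0&i\omega^{-1}\\-i\omega&0\end{pmatrix}\quad\mbox{or}\quad\frac1\omega\begin{pmatrix}\xi&R\\R&-\xi\end{pmatrix},
\end{equation}
in case (KG) or (D), respectively. In case (D) we have used that Clifford multiplication by the unit normal and by $\eta/|\eta|$ are anticommuting self-adjoint involutions.

On the line, $\cH=H(\R)$. The space attached to a half-line consists of all elements supported in its closure, as one sees by translating, cutting off and mollifying. The same holds for half-spaces in $\cH^0$. There the cutoffs $\zeta(x/t)$ are uniformly bounded on $\cH^0$, by Lemma \ref{sobolev} and dilation invariance, and so they converge strongly to the identity as $t\to\infty$ if $\zeta=1$ near $0$.

\subsection{The Wiener-Hopf problem on the line}

The symbol of $\fg_s$ is a $2\times2$ matrix. Its Wiener-Hopf problem becomes scalar on the double cover $\xi=R\sinh\beta$ of the upper half-plane. This rapidity variable, and determinants of the type obtained below, are familiar from the theory of twist fields \cite{smj}.

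\begin{prop}
\label{line}
For the symbols \eqref{linesymbol}, with $A=(-\infty,0)$ and $B=(1,\infty)$, there are unitaries $U_A$ and $U_B$ from $(\cH_A,\fg_s)$ and $(\cH_B,\fg_s)$ onto $L^2(\R)$ such that $U_BT_sU_A^{-1}=b(s)\sT_{s,R}$.
\end{prop}

\begin{proof}
For a test section $u$, set $\Psi_u(\beta):=\mathsf e(\beta)\hat u(R\sinh\beta)$. The row vector $\mathsf e(\beta)$ is
$$(2\pi)^{-1/2}(R\cosh\beta,\ i)\quad\mbox{or}\quad(R/2\pi)^{1/2}(\e^{\beta/2},\ \e^{-\beta/2}),$$
in case (KG) or (D), respectively. Using $\rd\xi/\omega=\rd\beta$ and $\omega\pm\xi=R\e^{\pm\beta}$, Plancherel's formula gives
\begin{equation}
\label{twolines}
(\fg+\fh)(u,u)=\int_\R|\Psi_u(\beta)|^2\rd\beta,\quad(\fg-\fh)(u,u)=\int_\R|\Psi_u(\beta\pm i\pi)|^2\rd\beta.
\end{equation}

If $u$ is supported in $A$, then $\Psi_u$ decays rapidly in the strip $0\leq\operatorname{Im}\beta\leq\pi$. Put $G_u(\theta):=\Psi_u(\theta+i\pi/2)$. The boundary values of $\Psi_u$ on the lower and upper edge are $\e^{\pi D/2}G_u$ and $\e^{-\pi D/2}G_u$. Since $\fg_s=\frac{1+s}{2}(\fg+\fh)+\frac{1-s}{2}(\fg-\fh)$, we obtain
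$$\fg_s(u,u)=\langle G_u,(\cosh\pi D+s\sinh\pi D)G_u\rangle_{L^2}.$$
Thus $U_Au:=w_s(D)^{-1}G_u$ extends to an isometry. By continuity, $\Psi_u|_\R=\e^{\pi D/2}w_s(D)U_Au$ for all $u\in\cH_A$.

To see that $U_A$ is onto, take $G$ with $\hat G\in C_c^\infty(\R)$, and set $\Psi(\beta):=G(\beta-i\pi/2)$. Solve the linear system
$$\mathsf e(\beta)z=\Psi(\beta),\quad\mathsf e(i\pi-\beta)z=\Psi(i\pi-\beta)$$
for $z\in\C^2$. Its determinant is a nonzero multiple of $\cosh\beta$. The only zero in the strip is a simple zero at $\beta=i\pi/2$, where the two equations coincide. By Cramer's rule, $z$ is holomorphic and bounded in the strip. It is invariant under $\beta\mapsto i\pi-\beta$, so it is a bounded holomorphic function of $\xi=R\sinh\beta$ in the upper half-plane. By the Paley-Wiener theorem and \eqref{twolines}, $z=\hat u$ for some $u\in\cH_A$. Then $U_Au=w_s(D)^{-1}G$, and such functions are dense in $L^2(\R)$.

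For $v$ supported in $B$, put $v_0:=v(\cdot+1)$ and $G_v'(\theta):=\Psi_{v_0}(\theta-i\pi/2)$. The same argument in the strip $-\pi\leq\operatorname{Im}\beta\leq0$ shows that $U_Bv:=w_{-s}(D)^{-1}G_v'$ is unitary. Finally, $q(v,u)=(\fg+\fh)(v,u)$, and moving the contour to $\R+i\pi/2$ gives
$$q(v,u)=\int_\R\overline{\Psi_{v_0}(\beta)}\,\e^{iR\sinh\beta}\,\Psi_u(\beta)\,\rd\beta=\int_\R\overline{G_v'(\theta)}\,\e^{-R\cosh\theta}\,G_u(\theta)\,\rd\theta.$$
The proposition now follows from \eqref{cross}.
\end{proof}

The next identity reproduces the leading term $\frac18K_0(2R)$ found in \cite{ccd} for one space dimension. Here $K_0$ is the modified Bessel function.

\begin{lem}
\label{hsnorm}
For $R>0$, we have $\int_{-1}^1\tr(\sT_{s,R}^*\sT_{s,R})\,\rd s=\frac12K_0(2R)$.
\end{lem}

\begin{proof}
Write $s=\tanh\pi\tau$. Then $w_s(D)^2=\cosh\pi\tau/\cosh\pi(D+\tau)$ is convolution with $\cosh(\pi\tau)\,\e^{-i\tau\theta}/(2\pi\cosh\frac\theta2)$. Hence
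$$\frac{\tr(\sT_{s,R}^*\sT_{s,R})}{\cosh^2\pi\tau}=\int_\R\int_\R\frac{\e^{-R\cosh\theta-R\cosh\theta'}\,\e^{2i\tau(\theta-\theta')}}{4\pi^2\cosh^2\frac{\theta-\theta'}{2}}\,\rd\theta\,\rd\theta'.$$
Since $\rd s=\pi\,\rd\tau/\cosh^2\pi\tau$, Fourier inversion shows that the integral in the lemma equals $\frac14\int_\R\e^{-2R\cosh\theta}\rd\theta=\frac12K_0(2R)$.
\end{proof}

\subsection{Traces per unit area}

Fix $s$. For $t>0$, define $Q^0_t$ in the same way as $Q_{p,r}$, using the flat model, the hyperplane $x_n=0$, the point $p=0$ and the radius $r=t$. Define $L^0_t$ by
$$\fg^0_s(v,L_t^0u)=b(s)\,\ell^0(v,Q^0_tu).$$
These operators are of trace class by Lemma \ref{bumps}, and they are unitarily equivalent by dilation invariance. So $L^0:=\int_1^\infty L^0_t\,t^{-n}\rd t$ is of trace class.

\begin{prop}
\label{perarea}
For every $k\geq1$,
$$\tr\big((\Pi^0_A\Pi^0_B)^kL^0\big)=M_k(s):=\frac{N_0}{(2\pi)^{n-1}}\int_{\R^{n-1}}\tr\big(b(s)^2\,\sT_{s,|\eta|}^*\sT_{s,|\eta|}\big)^k\,\rd\eta,$$
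and the integral is finite.
\end{prop}

\begin{proof}
Write $\langle\cdot,\cdot\rangle$ for $\fg_s^0$ and for the scalar products of its fibers. Let $\tau_z$ denote translation by $z\in\R^{n-1}$. Let $u$ and $v$ be products of a function of $x'$, with Fourier transform in $C_c^\infty(\R^{n-1}\setminus\{0\})$, and a test section in $x_n<0$ and $x_n>1$, respectively. The partition of unity in the proof of Proposition \ref{decomp}, now with $r_0=\infty$, gives
$$\langle v,u\rangle=\int_{\R^{n-1}}\langle v,\tau_zL^0\tau_{-z}u\rangle\,\rd z.$$
Write $L^0=\sum_jg_j\langle h_j,\cdot\rangle$ with $\sum_j\|g_j\|\|h_j\|<\infty$. The fiber norms of $u$ and $v$ are bounded in $\eta$, so Plancherel's formula in $z$ yields
$$\int\langle v(\eta),u(\eta)\rangle\,\rd\eta=\int\langle v(\eta),L(\eta)u(\eta)\rangle\,\rd\eta,\quad L(\eta):=\sum_jg_j(\eta)\langle h_j(\eta),\cdot\rangle.$$
The trace norm of $L(\eta)$ is integrable in $\eta$. Varying $u$ and $v$, we find that $\Pi_B(\eta)\Pi_A(\eta)=\Pi_B(\eta)L(\eta)\Pi_A(\eta)$ for almost every $\eta$. Therefore
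\begin{align*}
\tr\big((\Pi^0_A\Pi^0_B)^kL^0\big)&=\sum_j\langle h_j,(\Pi^0_A\Pi^0_B)^kg_j\rangle=\int\tr\big((\Pi_A(\eta)\Pi_B(\eta))^kL(\eta)\big)\frac{\rd\eta}{(2\pi)^{n-1}}\\
&=\int\tr\big(\Pi_A(\eta)\Pi_B(\eta)\Pi_A(\eta)\big)^k\frac{\rd\eta}{(2\pi)^{n-1}}.
\end{align*}
The last integral equals $M_k(s)$ by Proposition \ref{line}.
\end{proof}

\section{The limit of a thin corridor}
\label{sec:limit}

It remains to compare the problem on $\Sigma$ with the model. We call $p\in\partial\Omega$ \emph{regular} if the following holds as $\epsilon\to0$, in suitably rotated normal coordinates at $p$.
\begin{enumerate}
\item[i)] For each $\delta>0$ and each ball, eventually $\{x_n<-\delta\}\subseteq\epsilon^{-1}\Omega\subseteq\{x_n<\delta\}$ within that ball.
\item[ii)] The rescaled surface measures converge vaguely to the Lebesgue measure on $\{x_n=0\}$.
\end{enumerate}
Almost every $p$ is regular, by Rademacher's theorem and the Lebesgue differentiation theorem applied to a local graph function. Condition i) implies that eventually $\{x_n>1+\delta\}\subseteq\epsilon^{-1}B_\epsilon\subseteq\{x_n>1-\delta\}$ within any given ball.

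\subsection{Convergence of the boundary problems}

Fix $s$, a regular point $p$ and a sequence $\epsilon\to0$, and write $J_\epsilon:=J_{p,\epsilon}$. We use the usual notions of convergence in varying Hilbert spaces, cf.\ \cite{ks}. A bounded sequence $u_\epsilon\in\cH$ converges \emph{weakly} to $u\in\cH^0$ if $\fg(J_\epsilon f,u_\epsilon)\to\fg^0(f,u)$ for all test sections $f$. It converges \emph{strongly} if also $\|u_\epsilon\|\to\|u\|$.

By Lemma \ref{scaling}b), $J_\epsilon f\to f$ strongly. Strong convergence is then equivalent to the existence, for each $\delta>0$, of a test section $f$ with
$$\|u-f\|<\delta\quad\mbox{and}\quad\limsup\|u_\epsilon-J_\epsilon f\|<\delta.$$
As in a fixed Hilbert space, bounded sequences have weakly convergent subsequences, and the norm is weakly lower semicontinuous. The form $\fg$ passes to the limit when one argument converges strongly and the other weakly.

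Define $\Lambda$ by $\ell=\fg_s(\cdot,\Lambda\,\cdot)$. It equals $(1+s\Theta)^{-1}\Theta$ in case (KG) and $(1+s\Theta)^{-1}$ in case (D).

\begin{prop}
\label{projections}
If $v_\epsilon\to v$ strongly, then $Yv_\epsilon\to Y^0v$ strongly, where $Y$ is any of the operators $\Theta$, $\Lambda$, $\Pi_A$ and $\Pi_B$.
\end{prop}

\begin{proof}
By Lemma \ref{scaling}b), $\Theta J_\epsilon f\to\Theta^0f$ weakly. The operator $\Theta$ is a contraction, while $\Theta^0=Q^0$ is a self-adjoint involution. Hence
$$\limsup\|\Theta J_\epsilon f\|\leq\|f\|=\|\Theta^0f\|,$$
and the convergence is strong. The claim for $\Theta$ follows by approximation, and the claim for $\Lambda$ from the Neumann series. Consequently $\ell$ and $\fg_s$ also pass to the limit when one argument converges strongly and the other weakly.

Let $u$ be the weak limit of a subsequence of $u_\epsilon:=\Pi_Av_\epsilon$. If $f$ is supported in $\{x_n>0\}$, then eventually $\ell(J_\epsilon f,u_\epsilon)=0$ by i). Thus $\ell^0(f,u)=0$, which shows that $u$ is supported in $\{x_n\leq0\}$, so $u\in\cH^0_A$. If $f$ is supported in $\{x_n<0\}$, then eventually $J_\epsilon f\in\cH_A$ and $\fg_s(J_\epsilon f,v_\epsilon-u_\epsilon)=0$. Thus $\fg^0_s(f,v-u)=0$. It follows that $u=\Pi_A^0v$, and that the whole sequence converges weakly. Moreover,
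$$\fg_s(u_\epsilon,u_\epsilon)=\fg_s(v_\epsilon,u_\epsilon)\to\fg^0_s(v,u)=\fg_s^0(u,u).$$
So the $\fg_s$-norm of $u_\epsilon-J_\epsilon f$ converges to the $\fg^0_s$-norm of $u-f$ for every $f$, and the convergence is strong. The proof for $\Pi_B$ is the same.
\end{proof}

\subsection{Asymptotics of traces}

\begin{thm}
\label{moments}
For $|s|<1$ and $k\geq1$,
$$\lim_{\epsilon\to0}\,\epsilon^{n-1}\tr(T_s^*T_s)^k=M_k(s)\vol_{n-1}(\partial\Omega).$$
\end{thm}

\begin{proof}
Define $L_{p,r}$ on $\cH$ by $\fg_s(v,L_{p,r}u)=b(s)\ell(v,Q_{p,r}u)$. For fixed $s$, these operators are bounded in trace norm by Lemma \ref{bumps}. By \eqref{cross} and Proposition \ref{decomp},
$$\Pi_B\Pi_A=\int_\epsilon^{r_0}\int_{\partial\Omega}\Pi_BL_{p,r}\Pi_A\,\rd S(p)\,\frac{\rd r}{r^n}+O(1)$$
in trace norm. Put $Y_\epsilon:=(\Pi_A\Pi_B)^k$. Then $\tr(T_s^*T_s)^k=\tr(Y_\epsilon\Pi_B\Pi_A)$ and $\Pi_AY_\epsilon\Pi_B=Y_\epsilon$. Substituting $r=\epsilon t$, we get
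\begin{equation}
\label{traceint}
\epsilon^{n-1}\tr(T_s^*T_s)^k=\int_{\partial\Omega}\int_1^{r_0/\epsilon}\tr(Y_\epsilon L_{p,\epsilon t})\,\frac{\rd t}{t^n}\,\rd S(p)+O(\epsilon^{n-1}).
\end{equation}

Fix $t$ and a regular point $p$. Since $J_{p,\epsilon t}=J_\epsilon J^0_t$, the expansion \eqref{bumpexp} gives
$$\tr(Y_\epsilon L_{p,\epsilon t})=b(s)\sum_{\alpha,\beta}c_{\alpha\beta}(\epsilon)\,\fg_s\big(\Lambda J_\epsilon J^0_tf_\beta,\ Y_\epsilon\Lambda J_\epsilon J^0_tf_\alpha\big).$$
By Lemma \ref{scaling}c) and ii), the rescaled kernel of $Q_{p,\epsilon t}$ converges to that of $Q^0_t$. So each $c_{\alpha\beta}(\epsilon)$ converges to the corresponding coefficient of the model. Each scalar product converges by Proposition \ref{projections}, and the series is dominated by the bounds of Lemma \ref{bumps}. Hence
$$\tr(Y_\epsilon L_{p,\epsilon t})\to\tr\big((\Pi_A^0\Pi_B^0)^kL_t^0\big).$$
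These traces are uniformly bounded, and $t^{-n}$ is integrable on $[1,\infty)$. The theorem follows from \eqref{traceint}, dominated convergence and Proposition \ref{perarea}.
\end{proof}

\subsection{The area law}
\label{subsec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
The operators $T_s$ are compact by Corollary \ref{schatten}. By Proposition \ref{detformula},
\begin{equation}
\label{final}
\epsilon^{n-1}I(\Omega:B_\epsilon)=\int_{-1}^1\int F\,\rd\rho_{\epsilon,s}\,\rd\nu(s).
\end{equation}
By Proposition \ref{uniform}, the inner integral is bounded by $Cb(s)^2(1-|s|)^{-3/4}$, which is $\nu$-integrable. Hence $I(\Omega:B_\epsilon)$ is finite for $\epsilon<r_0$, and by monotonicity for all $\epsilon$.

Fix $s$. Theorem \ref{moments} states that all moments of $\rho_{\epsilon,s}$ converge to those of the finite measure
$$\rho_s:=\frac{N_0\vol_{n-1}(\partial\Omega)}{(2\pi)^{n-1}}\int_{\R^{n-1}}\sum_j\lambda_j(\eta)^2\,\delta_{\lambda_j(\eta)^2}\,\rd\eta,\quad\lambda_j(\eta):=\lambda_j(b(s)\sT_{s,|\eta|}).$$
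All of these measures live on $[0,1]$, so $\rho_{\epsilon,s}\to\rho_s$ weakly. For $a>1$ the function $\min(F,a)$ is continuous on $[0,1]$. By Proposition \ref{uniform}, replacing $F$ by $\min(F,a)$ changes $\int F\,\rd\rho_{\epsilon,s}$ by $O(1/a)$, uniformly in $\epsilon$. Letting $\epsilon\to0$ and then $a\to\infty$, we obtain
$$\lim_{\epsilon\to0}\int F\,\rd\rho_{\epsilon,s}=\int F\,\rd\rho_s=\frac{N_0\vol_{n-1}(\partial\Omega)}{(2\pi)^{n-1}}\int_{\R^{n-1}}\cD(b(s)\sT_{s,|\eta|})\,\rd\eta.$$
Dominated convergence in \eqref{final} now gives \eqref{arealaw} with the stated constants.

The limit is finite, so applying the result to a ball in the Minkowski vacuum shows that $\kappa_{\rm KG}<\infty$. For a compact contraction $T$, the convexity of $-\log(1-t)$ gives
$$\tr T^*T\leq s^{-2}\cD(sT)\leq\cD(T).$$
Together with Lemma \ref{hsnorm}, this yields
$$\kappa_{\rm KG}\geq\frac{\kappa_{\rm D}}{N}\geq\frac{1}{8(2\pi)^{n-1}}\int_{\R^{n-1}}K_0(2|\eta|)\,\rd\eta.$$
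Since $\int_0^\infty R^{n-2}K_0(2R)\,\rd R=\frac14\Gamma(\frac{n-1}{2})^2$, this is \eqref{kappabounds}.
\end{proof}

\appendix

\section{Multiplication by a steep cutoff}

We use Cwikel's theorem \cite{cwikel} in the following form. For $n\geq2$ and $0\leq V\in L^n(\R^n)$,
\begin{equation}
\label{cwikeleq}
\lambda_j\big(V^{1/2}(1+\Delta)^{-1/4}\big)\leq C_n\Big(j^{-1}\int V^n\Big)^{1/2n}.
\end{equation}

\begin{lem}
\label{cutoff}
Let $Z\subseteq\R^n$ be a compact set whose $t$-neighborhood has volume at most $C_0t$ for $0<t\leq1$. Let $0<\epsilon<1$, and let $\chi$ be smooth and supported in a fixed ball. Assume that $|\chi|\leq1$ and $|\nabla\chi|\leq C_0/\epsilon$ everywhere, and that $|\nabla\chi|\leq C_0$ outside the $C_0\epsilon$-neighborhood of $Z$. Then multiplication by $\chi$ on $H^{\pm1/2}(\R^n)$ satisfies
$$\lambda_j(\chi)\leq C\big(1+(\epsilon^{n-1}j)^{-1/2n}\big),$$
with $C$ independent of $\epsilon$ and $j$.
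\end{lem}

\begin{proof}
An operator and its adjoint have the same singular values, so it suffices to consider $H^{1/2}$. The description of the $H^{1/2}$-norm by differences gives
$$\|\chi u\|_{H^{1/2}}^2\leq C\|u\|^2_{H^{1/2}}+C\int V|u|^2,\quad V(x):=\int\frac{|\chi(x)-\chi(y)|^2}{|x-y|^{n+1}}\,\rd y.$$
Let $t$ be the distance from $x$ to $Z$. The global Lipschitz bound gives $V(x)\leq C/\epsilon$. If $t\geq2C_0\epsilon$, splitting the integral at $|x-y|=t/2$ gives $V(x)\leq C+C/t$. For large $x$ we have $V(x)\leq C|x|^{-n-1}$. The assumption on $Z$ now implies that $\int V^n\leq C\epsilon^{1-n}$. The lemma follows from \eqref{cwikeleq} and the min-max principle.
\end{proof}

\end{document}
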